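\documentclass{amsart}
\usepackage[left=2.65cm,right=2.65cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\CC{\mathbb{C}}
\def\DD{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\curl{curl}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\renewcommand{\theenumi}{\roman{enumi}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
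\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Dissipative solutions of ideal MHD at the critical regularity]{Locally dissipative solutions of ideal MHD\\ at the critical Onsager regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct bounded weak solutions of the ideal MHD equations on $\TT^2$ and on $\TT^3$ that belong to the critical space $L^\infty_tB^{1/3}_{3,\infty}$, satisfy the local energy inequality, have strictly decreasing kinetic and magnetic energies, and do not conserve the cross helicity. In three dimensions, the magnetic field has zero mean, is bounded away from zero and has any prescribed nonzero helicity. This proves the flexible side of the $L^3$-based Onsager conjecture for ideal MHD at the endpoint and in its locally dissipative form, in both dimensions. The planar solutions are smooth outside two circles, and describe two Alfv\'en waves that annihilate each other in a standing front. The proof does not use convex integration. The front is built from an infinite hierarchy of vortex pairs in exact equilibrium, which we obtain from a fixed point argument.
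\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An incompressible fluid with neither viscosity nor electrical resistance is described by the equations of ideal magnetohydrodynamics (MHD). The unknowns are the {\em velocity}~$v$, the {\em magnetic field}~$B$ and the {\em total pressure}~$p$, and they satisfy
\begin{subequations}\label{MHD}
\begin{align}
&\partial_t v+v\cdot\nabla v-B\cdot\nabla B+\nabla p=0,\label{MHDa}\\
&\partial_t B+v\cdot\nabla B-B\cdot\nabla v=0,\label{MHDb}\\
&\Div v=\Div B=0.
\end{align}
\end{subequations}
We consider this system on $\TT^d:=(\RR/2\pi\ZZ)^d$, with $d=2$ or $d=3$. A weak solution is a triple that satisfies the divergence form of~\eqref{MHD} in the sense of distributions.

\subsection{Conserved quantities and the local energy balance}

Along a smooth solution, the {\em total energy}\/ and the {\em cross helicity}
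\[
\mathcal E(t):=\int_{\TT^d}\big(|v|^2+|B|^2\big)\,dx,\qquad \mathcal H_\times(t):=\int_{\TT^d}v\cdot B\,dx
\]
are constant. When $d=3$ and $B$ has zero mean, so is the {\em magnetic helicity}
\[
\mathcal H(t):=\int_{\TT^3}B\cdot\curl^{-1}B\,dx .
\]
The last conservation law is much more robust than the other two, and it holds in particular for all bounded weak solutions~\cite{KL}. Its planar counterpart is the transport of the {\em flux function}~$A$, defined by $B=\nabla^\perp A$ with $\nabla^\perp:=(-\partial_2,\partial_1)$.

Following Duchon and Robert~\cite{DR}, one can locate the loss of energy of a bounded weak solution by means of the distribution~$D$ defined by
\begin{equation}\label{E.D}
\partial_t\frac{|v|^2+|B|^2}{2}+\Div\left[\Big(\frac{|v|^2+|B|^2}{2}+p\Big)v-(v\cdot B)B\right]=-D .
\end{equation}
The solution satisfies the {\em local energy inequality}\/, or is {\em locally dissipative}\/, if $D\geq0$. This means that energy is not created anywhere. It is the condition inherited by strong $L^3$ limits of smooth viscous and resistive flows.

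\subsection{The Onsager problem for ideal MHD}

For $0<s<1$, a function $f\in L^q$ belongs to the Besov space $B^s_{q,\infty}$ if $\norm{f(\cdot+h)-f}_{L^q}=O(|h|^s)$, and to $B^s_{q,c_0}$ if this quantity is $o(|h|^s)$ as $h\to0$. The energy flux across a given scale is controlled by the third moments of the increments. Using this fact, as Constantin, E and Titi~\cite{CET} had done for the Euler equations, Caflisch, Klapper and Steele~\cite{CKS} proved conservation of energy for ideal MHD above the exponent~$\frac13$. The refinement due to Cheskidov, Constantin, Friedlander and Shvydkoy~\cite{CCFS}, which was adapted to MHD by Kang and Lee~\cite{KL} and does not depend on the dimension, gives conservation in $L^3_tB^{1/3}_{3,c_0}$. Thus $L^3_tB^{1/3}_{3,\infty}$ is the critical space. It contains divergence-free fields with nonvanishing flux~\cite{Eyink,CCFS}, but these examples do not solve any equation.

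For the Euler equations, convex integration produces non-conservative solutions with any H\"older exponent below~$\frac13$~\cite{Isett,BDSV,GR}. We refer to~\cite{IsettEnd} for a borderline improvement, to~\cite{NV,GKN} for intermittent and locally dissipative solutions in $B^s_{3,\infty}$ with $s<\frac13$, and to~\cite{CP} for forced flows near the critical regularity. The corresponding conjecture for MHD appears in~\cite{BV}. Here one is interested in solutions whose magnetic field takes part in the dynamics, since any Euler flow solves~\eqref{MHD} with $B=0$.

Bounded non-conservative solutions of~\eqref{MHD} were obtained in~\cite{BLN,FLS,FLS24}, and unbounded ones that do not even preserve~$\mathcal H$ in~\cite{BBV,FLS24}. Miao, Nie and Ye~\cite{MNY} reached every H\"older exponent below~$\frac13$ on~$\TT^3$ within a symmetry class in which the magnetic field is a passive scalar and $\mathcal H=0$. The first H\"older continuous examples with nonzero magnetic helicity, of class $C^{1/200}$, are due to Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas~\cite{EPP}, who perturb the fields by volume-preserving diffeomorphisms. Developing this idea, Giardi and Sz\'ekelyhidi reached all exponents below~$\frac15$~\cite{GS1}, and then all exponents below~$\frac13$~\cite{GS2}.

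These theorems leave three questions open. First, they do not reach the critical space. Second, they concern the total energy, and they give no sign for~$D$. Third, the mechanism of~\cite{EPP,GS1,GS2} is three-dimensional, because the wave vector of the oscillations must be orthogonal both to the magnetic field and to the velocity increment; see~\cite[Section~2.1]{EPP}. On~$\TT^2$, the solutions with a nontrivial magnetic field constructed in~\cite{MNY} have H\"older exponents below~$\frac15$.

\subsection{Main results and strategy of the proof}

In this paper we answer the three questions at once, in the $L^3$-based scale. We begin with the planar case.

\begin{theorem}\label{T.2D}
Let $T>0$ and $\delta>0$. There exists a bounded weak solution $(v,B,p)$ of ideal MHD on $\TT^2\times[0,T]$ with
\begin{equation}\label{E.reg}
(v,B)\in L^\infty\big([0,T],B^{1/q}_{q,\infty}\big)\cap C^0\big([0,T],L^q\big)\qquad\text{for all }1<q<\infty,
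\end{equation}
and in particular $(v,B)\in L^\infty_tB^{1/3}_{3,\infty}$, such that:
\begin{enumerate}
\item the solution is smooth outside two fixed circles, and $D$ is a nonnegative measure supported on them,
\item the kinetic energy and the magnetic energy are strictly decreasing functions of time,
\item the cross helicity is not conserved,
\item $|v|\leq\delta|B|$ almost everywhere.
\end{enumerate}
\end{theorem}

Properties (ii) and (iv) show that these solutions are far from the hydrodynamic regime. In three dimensions we can also prescribe the magnetic helicity.

\begin{theorem}\label{T.3D}
Let $T>0$ and $\mathcal H_0\in\RR\setminus\{0\}$. There exists a bounded weak solution of ideal MHD on $\TT^3\times[0,T]$ satisfying~\eqref{E.reg}, with $v$ and $B$ of zero mean, such that:
\begin{enumerate}
\item the local energy inequality holds,
\item the kinetic energy and the magnetic energy are strictly decreasing functions of time,
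\item the cross helicity is not conserved,
\item $|B|$ is bounded away from zero and $\mathcal H(t)=\mathcal H_0$ for all $t$.
\end{enumerate}
\end{theorem}

\begin{remark}
By the results recalled above, $B^{1/3}_{3,\infty}$ cannot be replaced by $B^{1/3}_{3,c_0}$ in either theorem. Our solutions are discontinuous, and their increments obey the same bounds as those of a Burgers shock. We therefore make no claim about the H\"older class~$C^{1/3}$. We do not prove either that the solutions arise as ideal limits.
\end{remark}

\begin{remark}
The solution in Theorem~\ref{T.3D} is independent of~$x_3$, although its magnetic field has three nontrivial components and is not passive. This invariance can be destroyed by adding a small Alfv\'en wave packet; see Remark~\ref{R.sym}.
\end{remark}

The construction also gives an exactly critical steady state in which the work of a smooth force is balanced by anomalous dissipation.

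\begin{corollary}\label{C.steady}
There exist $f\in C^\infty(\TT^2,\RR^2)$ and a bounded weak solution of
\[
\Div(u\otimes u)+\nabla P=f,\qquad \Div u=0
\]
on $\TT^2$, with $u\in B^{1/3}_{3,\infty}$, which is smooth outside a circle and for which $f\cdot u-\Div[(\frac12|u|^2+P)u]$ is a positive multiple of the length measure on that circle. In particular, $\int f\cdot u>0$.
\end{corollary}

For every $s\in\RR$, the pair $(v,B)=(u\cosh s,u\sinh s)$ is then a steady solution of ideal MHD with the same mechanical force.

Let us describe the solutions of Theorem~\ref{T.2D}. Two Alfv\'en waves travel in opposite directions along a uniform magnetic field. They enter a fixed strip from its two sides, and nothing comes out. Inside the strip the solution is steady and $v$ is parallel to~$B$. A classical transformation~\cite{GK,Bog} reduces such field-aligned states to steady Euler flows. What we need is then a planar steady Euler flow that joins two prescribed shear flows and whose Bernoulli function jumps along the streamlines. The jumps have both signs. However, the transformation multiplies them by the ratio of $v$ to~$B$, which also changes sign, and for the right pair of waves the product is a perfect square. This is how the local energy inequality arises.

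The main difficulty is to construct the front. A bounded Euler flow cannot dissipate on a hypersurface where it has one-sided traces~\cite{Shv,DIN}, so it must oscillate at all scales near the boundary of the strip. At the same time, criticality leaves room for oscillations of unit size and wavelength~$\ell$ only on a set of area~$O(\ell)$. We place in a uniform stream infinitely many rows of small vortex pairs, which become geometrically finer as they approach the boundary. Each row passes a prescribed stress on to the next one, and in the limit this stress acts on the fluid as a force concentrated on a curve. We prove that the positions, strengths and shapes of all the vortices can be chosen so that each of them is exactly in equilibrium.

Two of the ingredients are variants of known ideas. One is the desingularization of point vortices, for which we refer to~\cite{SV} and the references therein. The other is the existence of series of poles that vanish identically outside a domain, which goes back to Wolff~\cite{Wolff} and is related to the atomic decompositions of Coifman and Rochberg~\cite{CR}. We give proofs of the versions that we use.

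\subsection{Organization of the paper}
In Section~\ref{S.overview} we explain the construction informally and state the existence result for steady fronts, Proposition~\ref{P.front}. In Section~\ref{S.construction} we reformulate it as a fixed point problem. The estimates for the velocity and for the stress are derived in Sections~\ref{S.velocity} and~\ref{S.stress}, and the proof of the proposition is completed in Section~\ref{S.conclusion}. The main results are deduced from it in Section~\ref{S.main}. Two appendices contain the auxiliary lemmas on dipole sheets and vortex cores.

\section{Overview of the construction}\label{S.overview}

\subsection{Basic ideas}

From now on we use coordinates $(x,y)$ on the cylinder $\TT\times\RR$, write $z=x+iy$, and identify functions on the cylinder with periodic functions on~$\CC$. The front will occupy the strip
\[
S:=\TT\times(-1,1).
\]
To a planar velocity $u=\nabla^\perp\psi$ and a pressure $P$ we associate the complex velocity, the normalized vorticity and the Bernoulli function,
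\[
g:=u_2+iu_1=2\partial_z\psi,\qquad \nu:=\frac{\Delta\psi}{2\pi},\qquad \beta:=\frac{|u|^2}2+P .
\]
Then $\partial_{\bar z}g=\pi\nu$. Conversely, any $g$ for which $\partial_{\bar z}g$ is real comes from a divergence-free field. The complex velocity generated by a compactly supported vorticity is its Cauchy transform $\cC\nu:=z^{-1}*\nu$. For smooth fields, the steady Euler equations are equivalent to
\begin{equation}\label{E.Bern}
\nabla\beta=2\pi\nu\,\nabla\psi .
\end{equation}
We will use two identities. The first is the Blasius formula for the force on the vorticity contained in a rectangle~$Q$, which follows from Stokes' theorem:
\begin{equation}\label{E.Blasius}
\oint_{\partial Q}g^2\,dz=4\pi i\int_Q g\,\nu\,dx\,dy .
\end{equation}
The second gives the flux of momentum across a horizontal line:
\begin{equation}\label{E.flux}
u_2^2+P+iu_1u_2=g+\tfrac12(g-1)^2\qquad\text{wherever }\beta=\tfrac12 .
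\end{equation}

The rest of this subsection is heuristic. In $S$, the flow will be irrotational with $\beta=\frac12$, except in a family of small discs. To glue it to a given flow outside~$S$ we must match the fluxes of mass and momentum. By~\eqref{E.flux}, this amounts to prescribing the weak limits of $\re g$ and of $g+\frac12(g-1)^2$ at~$\partial S$. These limits can be prescribed separately only if $g$ oscillates.

Two point vortices $\pm\Gamma\delta_{z_0\pm\Gamma/2}$ are at rest in the uniform stream $g=1$, and from far away they look like the dipole $\Gamma^2(z-z_0)^{-2}$. A dense horizontal row of such pairs acts as a sheet of dipoles. If its density is constant it produces no field, but if the density is modulated at frequency~$k$ it produces a field that decays over distances of order~$k^{-1}$. We put one row at each distance $\ell_n=(2/3)^{|n|}$ from the boundary, and we use three mechanisms.

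First, if two consecutive rows are modulated at the same frequency, they exert a net force on each other. We can give this force any small, slowly varying complex value by choosing the amplitude and the phase of one modulation. If the frequency is a large multiple of~$\ell_n^{-1}$, the other rows hardly interfere. In this way we balance the local averages of the forces and carry the desired stress to the boundary.

Second, neighboring pairs in a dense row interact strongly, so the row behaves like a string under a very large load. It can absorb any oscillatory vertical force by a tiny vertical deflection. Horizontal forces are absorbed by giving each pair a tiny net circulation, which produces lift in the stream.

Third, the fields of the coarse rows do not decay on their way to the boundary, so their sum could be unbounded there. We prevent this by adding small modulations that cancel the total field outside~$S$. This exact shielding implies that the field is bounded inside.

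\subsection{Steady fronts}

The result of this construction is the following.

\begin{proposition}\label{P.front}
There exists $\eps_0>0$ with the following property. Let $P_\pm\in\RR$ and $\Psi_\pm\in C^\infty(\RR)$, and assume that $U_\pm:=\Psi_\pm'$ are $2\pi$-periodic and satisfy $\norm{U_\pm-1}_{C^2}+|P_\pm|\leq\eps_0$ and
\begin{equation}\label{E.RH}
\int_\TT U_+=\int_\TT U_-,\qquad \int_\TT(U_+^2+P_+)=\int_\TT(U_-^2+P_-).
\end{equation}
Then there are $\vartheta\in\RR$ and a bounded weak solution $(u,P)$ of the steady Euler equations on $\TT\times\RR$, with a Lipschitz stream function $\psi$ on $\RR^2$, such that:
\begin{enumerate}
\item $(\psi,P)=(\Psi_-(x),P_-)$ for $y<-1$, and $(\psi,P)=(\Psi_+(x-\vartheta),P_+)$ for $y>1$,
\item $(u,P)$ is smooth in $S$, where $|\nabla u|\leq C/(1-|y|)$,
\item $\beta=\frac12$ in $S$, except on a locally finite family of disjoint closed discs contained in~$S$.
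\end{enumerate}
\end{proposition}

The conditions~\eqref{E.RH} express the conservation of mass and momentum, so they are necessary. No condition is imposed on the energy. Indeed, let $\Phi$ be a smooth function of period $\int_\TT U_\pm$. The field $\Phi(\psi)u$ is divergence-free. So is $(\beta-\frac12)\Phi(\psi)u\,\one_S$, because by~(iii) and~\eqref{E.Bern} it is a bounded sum of smooth divergence-free fields with disjoint compact supports. Outside $S$, the field $(\beta-\frac12)\Phi(\psi)u$ is vertical and independent of~$y$. Hence
\begin{equation}\label{E.jump}
\Div\big(\beta\,\Phi(\psi)u\big)=\sum_\pm\pm\big(\beta-\tfrac12\big)\Phi(\psi)\,u_2\;\delta_{\{y=\pm1\}},
\end{equation}
where the coefficients are evaluated from outside~$S$.

Sections~\ref{S.construction}--\ref{S.conclusion} are devoted to the proof of Proposition~\ref{P.front}.

\section{Construction of the front}\label{S.construction}

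In this section we introduce a compact convex set of vortex configurations and a map on it whose fixed points are the desired fronts.

\subsection{Preliminaries}\label{SS.prelim}

We use a large integer $K$ and three small numbers $\rho,\eps,\eps_0$. They are fixed in the order $K,\rho,\eps,\eps_0$, each one depending on the previous ones. The constants implicit in $\lesssim$ and $O(\cdot)$ are absolute, while those in $O_\rho(\cdot)$ may depend on $K$ and~$\rho$. No constant depends on the indices $n,j$ below or on the configuration. We denote the supremum norm by $\norm{\cdot}$ and the unit disc by~$\DD$.

\subsubsection*{Boundary data}
After translating $\Psi_+$, we may assume that
\begin{equation}\label{E.norm}
\int_0^{2\pi}(\Psi_+-\Psi_-)\,dx=0.
\end{equation}
For $|\vartheta|\leq1$, set $U_-^\vartheta:=U_-$ and $U_+^\vartheta:=U_+(\cdot-\vartheta)$. These functions have the same mean~$\bar U$. Using Fourier series, we find a unique holomorphic function $g_0$ on~$S$, continuous up to the boundary, with mean $\bar U$ and with real part $U^\vartheta_\pm$ on $y=\pm1$. It satisfies $\norm{g_0-1}\lesssim\eps_0$. In view of~\eqref{E.flux}, we define
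\begin{equation}\label{E.c}
c_\pm:=2\eps^{-4}\big[(U_\pm^\vartheta)^2+P_\pm-g_0|_{y=\pm1}\big].
\end{equation}
Both $g_0$ and $c_\pm$ depend continuously on $\vartheta$ in the supremum norm. Taking $\eps_0$ small and using~\eqref{E.RH}, we have
\begin{equation}\label{E.data}
\norm{g_0-1}\leq\eps^4,\qquad\norm{c_\pm}\leq\rho^3,\qquad\int_\TT c_+=\int_\TT c_- .
\end{equation}

\subsubsection*{Rows and boxes}
For $n\in\ZZ$, let
\[
\ell_n:=(2/3)^{|n|},\qquad y_n:=\sgn(n)(1-\ell_n),\qquad d_n:=y_{n+1}-y_n,\qquad L_n:=\{y=y_n+d_n/2\}.
\]
The $n$th row will lie close to the line $y=y_n$. Note that $d_{n-1},d_n\in\{\ell_n/3,\ell_n/2\}$, and that
\begin{equation}\label{E.dist}
|y-y_n|\geq\begin{cases}\ell_n/6&\text{on }L_{n-1}\cup L_n,\\ 4\ell_n/9&\text{on any other line }L_{n'},\\ \ell_n+|y|-1&\text{outside }S.\end{cases}
\end{equation}
The row consists of $N_n:=\lceil2\pi\rho^{-6}\ell_n^{-1}\rceil$ pairs per period, so its spacing $s_n:=2\pi/N_n$ is comparable to $\rho^6\ell_n$. For $j\in\ZZ$ we set $x_{nj}:=js_n$ and $I_{nj}:=[x_{nj}-s_n/2,x_{nj}+s_n/2]$. We denote by $Q_{nj}$ the closed rectangle over $I_{nj}$ that lies between $L_{n-1}$ and~$L_n$. These boxes tile~$S$.

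\subsubsection*{Frequencies}
The rows $n$ and $n+1$ interact at the frequency $k_n:=\lceil K/d_n\rceil$ if $n\geq0$, and $k_n:=\lceil(K+1)/d_n\rceil$ if $n<0$. For large $K$,
\begin{equation}\label{E.freq}
K\leq k_nd_n\leq K+2,\qquad |k_n-k_{n'}|\gtrsim\ell_n^{-1}\quad\text{if }0<|n-n'|\leq2 .
\end{equation}
Fix an even function $\varphi\in C^\infty_c((-2,2))$ that equals~1 on $[-1,1]$. Let $\Pi_n$ and $\mathcal I_n$ be the Fourier multipliers on $\TT$ with symbols
\[
\varphi(\rho^{-3}\ell_nk)\qquad\text{and}\qquad-k^{-2}\big[1-\varphi(3\rho^{-3}\ell_nk)\big].
\]
The functions $\varphi(t)$, $t\varphi(t)$ and $t^{-r}(1-\varphi(t))$, with $r=0,1,2$, are Fourier transforms of finite measures on~$\RR$. By scaling and periodization,
\begin{equation}\label{E.mult}
\norm{\Pi_nf}\lesssim\norm f,\qquad\norm{\Pi_nf'}\lesssim\frac{\rho^3}{\ell_n}\norm f,\qquad\norm{\partial_x^r\mathcal I_nf}\lesssim\Big(\frac{\ell_n}{\rho^3}\Big)^{2-r}\norm f\quad(r=0,1,2).
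\end{equation}

\subsubsection*{Dipole sheets}
For a real function $m\in L^\infty(\TT)$, the field of the sheet of dipoles of density $\ell_nm$ on $y=y_n$ is
\begin{equation}\label{E.W}
W_n[m](z):=\ell_n\int_\RR\frac{m(t)\,dt}{(z-t-iy_n)^2}=-2\pi\ell_n\sum_{\pm k>0}|k|\,\widehat m(k)\,e^{ik(z-iy_n)}\qquad\text{for }\pm(y-y_n)>0 .
\end{equation}
In particular, $W_n[1]=0$. We measure the field of a row by the quantity
\[
[W]_{n,c}:=\sup_{|y-y_n|\geq c\ell_n}\frac{|y-y_n|\,|W(z)|+|y-y_n|^2\,|W'(z)|}{\ell_n}.
\]
Let $\cB$ be the space of periodic holomorphic functions $E$ on $\{|y|>1\}$ that tend to zero as $|y|\to\infty$ and satisfy
\[
\norm E_\cB:=\sup_{|y|>1}\,(|y|-1)\,|E'(z)|<\infty .
\]
Its closed balls are compact for locally uniform convergence. The shielding is based on the following lemma, which is proved in Appendix~\ref{A.sheets}.

\begin{lemma}\label{L.shield}
To each $E\in\cB$ one can associate real trigonometric polynomials $b_n[E]$, $n\in\ZZ$, of degree $O(\ell_n^{-1})$, such that
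\[
\norm{b_n[E]}\lesssim\norm E_\cB,\qquad\sum_{n\in\ZZ}W_n\big[b_n[E]\big]=E\quad\text{on }\{|y|>1\}.
\]
Each $b_n[E]$ is an $\RR$-linear function of finitely many Fourier coefficients of~$E$.
\end{lemma}

\subsubsection*{Vortex cores}
The shape of a vortex in a weak external stream function~$q$ is given by the next lemma, which is proved in Appendix~\ref{A.cores}.

\begin{lemma}\label{L.core}
There are a nonnegative function $F\in C^\infty_c((-1,1))$, constants $c_0,C_0>0$ and a continuous map $q\mapsto\phi$, from the closed ball of radius $c_0$ in $C^0(\overline\DD)$ into $C^0(\overline\DD)$, with the following properties. Writing $J:=\int_\DD F(\phi)$ and $\Omega[q]:=F(\phi)/J$,
\begin{enumerate}
\item $\norm\phi$, $1/J$ and $\norm{\Omega[q]}$ are at most $C_0$, and $\phi>1$ for $|z|\geq\frac12$,
\item $\phi/J-\log|\cdot|*\Omega[q]-q$ is an affine function on $\DD$.
\end{enumerate}
\end{lemma}

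We denote by $\mathcal P$ the set of probability densities supported in $\{|z|\leq\frac12\}$ and bounded by~$C_0$, with the weak-$*$ topology of~$L^\infty$.

\subsection{The unknowns}

\begin{definition}\label{D.conf}
A {\em configuration}\/ consists of a number $\vartheta\in[-1,1]$, a function $E\in\cB$, complex trigonometric polynomials $a_n$ of degree at most $2\rho^3/\ell_n$, and families $\eta_{nj},\tau_{nj}\in\RR$, $\zeta_{nj}\in\CC$, $\Omega^\pm_{nj}\in\mathcal P$ that are $N_n$-periodic in~$j$, such that
\begin{gather}
\norm E_\cB\leq e^{-K},\qquad|\zeta_{nj}-1|\leq\eps^{1/2},\label{E.conf1}\\
\norm{a_n}\leq1,\qquad|\eta_{nj}|\leq\rho^{3/2}\ell_n,\qquad|\eta_{n,j+1}-\eta_{nj}|\leq\rho^{9/2}s_n,\qquad|\tau_{nj}|\leq\rho^{-7}\ell_n.\label{E.conf2}
\end{gather}
\end{definition}

With the product topology, the set $\mathcal X$ of all configurations is a compact, convex, metrizable subset of a locally convex space. The amplitudes $a_n$ control the force between consecutive rows and $E$ controls the shielding. The numbers $\eta_{nj}$, $\tau_{nj}$ and $\zeta_{nj}$ determine the height, the net circulation and the separation of each pair, and $\Omega^\pm_{nj}$ are the shapes of its two vortices.

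\subsection{The velocity field}

Given a configuration, the modulation of the $n$th row is
\begin{equation}\label{E.m}
m_n:=\sigma_n+b_n[E],\qquad\sigma_n:=\re(a_ne^{ik_nx})+\cos(k_{n-1}x).
\end{equation}
For large $K$ we have $\norm{m_n}\leq3$, and $\norm{m_n'}\lesssim K/\ell_n$ by Bernstein's inequality. We set
\[
M_{nj}:=s_n\ell_n\big(1+\rho\,m_n(x_{nj})\big),\qquad\Gamma_{nj}:=\eps M_{nj}^{1/2},\qquad r_n:=\eps^2\ell_n,
\]
\[
z_{nj}:=x_{nj}+i(y_n+\eta_{nj}),\qquad z^\pm_{nj}:=z_{nj}\pm\tfrac12\Gamma_{nj}\zeta_{nj},\qquad\nu^\pm_{nj}(z):=r_n^{-2}\,\Omega^\pm_{nj}\Big(\frac{z-z^\pm_{nj}}{r_n}\Big).
\]
The discs $|z-z^\pm_{nj}|\leq r_n$ will be called {\em cores}\/. Since $r_n/\Gamma_{nj}$ and $\Gamma_{nj}/s_n$ are $O_\rho(\eps)$, the two cores of a pair are disjoint and lie in the interior of~$Q_{nj}$. The normalized field of the $n$th row and the complex velocity in $S$ are
\begin{equation}\label{E.wn}
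w_n:=\eps^{-2}\sum_{j\in\ZZ}\Big[\Gamma_{nj}\,\cC(\nu^+_{nj}-\nu^-_{nj})+\eps^4\tau_{nj}\,\cC(\nu^+_{nj}-\nu^+_{n,j+1})\Big],\qquad g:=g_0+\eps^2\sum_{n\in\ZZ}w_n .
\end{equation}
The convergence of all the series in this section follows from the estimates of Sections~\ref{S.velocity} and~\ref{S.stress}. In $Q_{nj}$, the vorticity of $g$ is $\nu=\gamma^+_{nj}\nu^+_{nj}+\gamma^-_{nj}\nu^-_{nj}$, where
\begin{equation}\label{E.gamma}
\gamma^+_{nj}:=\Gamma_{nj}+\eps^4(\tau_{nj}-\tau_{n,j-1})=\Gamma_{nj}\big(1+O_\rho(\eps^3)\big),\qquad\gamma^-_{nj}:=-\Gamma_{nj}.
\end{equation}

For a general configuration $g$ need not be bounded, so we work with a modified field. For $z\in S$, let $z^*$ be its mirror image with respect to $y=1$ if $y\geq0$, and with respect to $y=-1$ if $y<0$. We define
\begin{equation}\label{E.wtilde}
\widetilde w(z):=\eps^{-2}(g_0(z)-1)+\sum_{n\in\ZZ}\big[w_n(z)-w_n(z^*)\big],\qquad\widetilde g:=1+\eps^2\widetilde w .
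\end{equation}
If $\sum_nw_n$ vanishes on $\{|y|>1\}$, then $\widetilde g=g$.

\subsection{The stress}

By~\eqref{E.Blasius}, we need to control the integral of $\widetilde w^2$ around each box. Its horizontal sides involve the functions
\[
G_n:=\widetilde w^2|_{L_n},
\]
which we regard as functions of~$x$. Let $\Lambda_{nj}(x):=(1-|x-x_{nj}|/s_n)_+$, and let $\theta_{nj}$ be the restriction of $\Lambda_{nj}-\one_{I_{nj}}$ to $[x_{nj},x_{n,j+1}]$. Then $\Lambda_{nj}-\one_{I_{nj}}=\theta_{nj}-\theta_{n,j-1}$ almost everywhere. Denoting by $e_{nj}$ the right side of~$Q_{nj}$, we define the {\em tension}
\begin{equation}\label{E.Sigma}
\Sigma_{nj}:=i\int_{e_{nj}}\widetilde w^2\,dy+\int\theta_{nj}\,(G_n-G_{n-1})\,dx ,
\end{equation}
so that
\begin{equation}\label{E.box}
\oint_{\partial Q_{nj}}\widetilde w^2\,dz=\Sigma_{nj}-\Sigma_{n,j-1}-\int\Lambda_{nj}\,(G_n-G_{n-1})\,dx .
\end{equation}

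The real part of the tension is approximately linear in the deflection of the row. To write down the main term, let $\cA$ be the convolution on $\ZZ$ with the sequence
\[
\alpha_j:=\sum_{d\geq1}\frac{(d-|j|)_+}{d^4}.
\]
Since $\sum_j\alpha_j=\sum_dd^{-2}<2<2\alpha_0$, a Neumann series shows that $\cA$ has a bounded inverse on $\ell^\infty(\ZZ)$, which commutes with shifts. The remainder is the real step function
\begin{equation}\label{E.R}
R_n(x):=\re\Sigma_{nj}-\frac{24\pi\ell_n^2}{s_n^2}\big[(\cA\eta_n)_{j+1}-(\cA\eta_n)_j\big],\qquad x_{nj}<x<x_{n,j+1}.
\end{equation}
We will prescribe the low frequencies of $G_n$ to be those of the distribution
\begin{equation}\label{E.target}
H_n:=c_+-\sum_{n'>n}R_{n'}'\quad\text{if }n\geq0,\qquad H_n:=c_-+\sum_{n'\leq n}R'_{n'}\quad\text{if }n<0 .
\end{equation}
The remaining frequencies will be absorbed by the rows, by means of
\begin{equation}\label{E.xi}
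\xi_n:=\mathcal I_n(G_n-G_{n-1}-R_n'),\qquad\Xi_{nj}:=\frac{\xi_n(x_{n,j+1})-\xi_n(x_{nj})}{s_n}.
\end{equation}

\subsection{The new configuration}

The field $f:=g-\gamma^\pm_{nj}\cC\nu^\pm_{nj}$ is holomorphic near the core centered at~$z^\pm_{nj}$. Let $q^\pm_{nj}$ be the real harmonic function on $\overline\DD$ that vanishes at the origin and satisfies
\begin{equation}\label{E.q}
2\partial_zq^\pm_{nj}(z)=\frac{r_n}{\gamma^\pm_{nj}}\big[f(z^\pm_{nj}+r_nz)-f(z^\pm_{nj})\big].
\end{equation}
Finally, let $\lambda_n:=2\pi^2\ell_n\ell_{n+1}k_n^2e^{-k_nd_n}$, and note that $\lambda_n\geq e^{-K}$ by~\eqref{E.freq}. We define a new configuration by
\begin{align}
E^\sharp&:=E-\rho^{-1}\sum_nw_n\big|_{\{|y|>1\}}, &\vartheta^\sharp&:=\frac1{2\pi\bar U}\int_S\im\widetilde g,\label{E.new1}\\
\zeta^\sharp_{nj}&:=\zeta_{nj}\Big(1-\int\widetilde g\,\nu^-_{nj}\Big), &(\Omega^\pm_{nj})^\sharp&:=\Omega[q^\pm_{nj}],\label{E.new2}\\
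\eta^\sharp_n&:=\frac{s_n}{24\pi\ell_n^2}\,\cA^{-1}\big(\re\xi_n(x_{nj})\big)_{j\in\ZZ}, &\tau^\sharp_{nj}&:=\frac1{4\pi}\im(\Xi_{nj}-\Sigma_{nj}),\label{E.new3}\\
a_n^\sharp&:=\Pi_n\Big(a_n-\frac{G_n-H_n}{\rho^2\lambda_n}\Big).\label{E.new4}
\end{align}
In the next two sections we show that this defines a map from $\mathcal X$ to itself.

\section{Estimates on the velocity field}\label{S.velocity}

We first compare each row with a sheet of dipoles and with the row of point dipoles
\[
w_n^0(z):=\sum_{j\in\ZZ}\frac{M_{nj}}{(z-z_{nj})^2}.
\]
We write $g_{nj}:=\gamma^+_{nj}\cC\nu^+_{nj}+\gamma^-_{nj}\cC\nu^-_{nj}$ for the field of a single pair.

\begin{lemma}\label{L.rows}
For every configuration,
\begin{equation}\label{E.row}
\big[w_n-\rho W_n[m_n]\big]_{n,1/6}\lesssim\rho^{3/2},\qquad[w_n]_{n,1/6}+[w_n^0]_{n,1/6}\lesssim\rho .
\end{equation}
On the vertical sides of $Q_{nj}$ we have
\begin{equation}\label{E.side}
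\widetilde w=w_n^0+O(\rho).
\end{equation}
In $Q_{nj}$, the function $g-g_{nj}$ is holomorphic and
\begin{equation}\label{E.local}
\widetilde g=1+g_{nj}+O_\rho(\eps^2),\qquad(g-g_{nj})'=O_\rho(\eps^2/\ell_n).
\end{equation}
\end{lemma}

\begin{proof}
We omit the index $n$ from the doubly indexed quantities. As $W_n[1]=0$,
\[
w_n^0-\rho W_n[m_n]=\ell_n\sum_j\int_{I_j}\left[\frac{1+\rho m_n(x_j)}{(z-z_j)^2}-\frac{1+\rho m_n(t)}{(z-t-iy_n)^2}\right]dt .
\]
For $t\in I_j$ we have $|z_j-t-iy_n|\lesssim\rho^{3/2}\ell_n$ and $|m_n(t)-m_n(x_j)|\lesssim K\rho^6$. If $|y-y_n|\geq\ell_n/6$, the integrand is therefore $O(\rho^{3/2}|z-t-iy_n|^{-2})$, and its derivative in $z$ is $O(\rho^{3/2}|z-t-iy_n|^{-3})$. Hence $[w_n^0-\rho W_n[m_n]]_{n,1/6}\lesssim\rho^{3/2}$.

Next, any two probability densities satisfy
\[
\cC(\nu_1-\nu_2)(z)=\iint\frac{z'-z''}{(z-z')(z-z'')}\,\nu_1(z')\,\nu_2(z'').
\]
If $z'$ and $z''$ lie in the cores centered at $z_j^+$ and $z_j^-$, then $z'-z''=\Gamma_j(1+O_\rho(\eps^{1/2}))$, and both points are at distance $O_\rho(\eps s_n)$ from~$z_j$. It follows that
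\begin{align*}
\eps^{-2}\Gamma_j\,\cC(\nu_j^+-\nu_j^-)&=\frac{M_j}{(z-z_j)^2}\big(1+O_\rho(\eps^{1/2})\big)&&\text{if }|z-z_j|\geq s_n/2,\\
\eps^2\tau_j\,\cC(\nu_j^+-\nu_{j+1}^+)&=\frac{M_j}{(z-z_j)^2}\,O_\rho(\eps^2)&&\text{if }|z-z_j|,\,|z-z_{j+1}|\geq s_n/2,
\end{align*}
with the corresponding bounds for the derivatives. Summing over $j$, we find that $w_n-w_n^0$ is $O_\rho(\eps^{1/2})$, both in the norm $[\,\cdot\,]_{n,1/6}$ and pointwise on the vertical sides of the boxes~$Q_j$. Together with Lemma~\ref{L.sheet}, this proves~\eqref{E.row}. The same bounds show that, in $Q_j$, the holomorphic function $w_n-\eps^{-2}g_{nj}$ is $O_\rho(1)$ and its derivative is $O_\rho(\ell_n^{-1})$. Here the terms containing $\tau_{j-1}$ and $\tau_j$ leave behind multiples of $\cC\nu^+_{j\mp1}$, which satisfy these estimates too.

Finally, $Q_j$ is at distance at least $\ell_{n'}/6$ from the line $y=y_{n'}$ for every $n'\neq n$. By~\eqref{E.row}, \eqref{E.data} and Lemma~\ref{L.sum}, in $Q_j$ we have $\widetilde w-w_n=O(\rho)$ and $(g-\eps^2w_n)'=O(\eps^2/\ell_n)$. This gives~\eqref{E.side} and~\eqref{E.local}.
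\end{proof}

Since $k_{n-1},k_n\geq2K/\ell_n$, the function $\sigma_n$ has no frequencies below $(2K-1)/\ell_n$. Lemma~\ref{L.sheet} then yields
\begin{equation}\label{E.signal}
\big[W_n[\sigma_n]\big]_{n,c}\lesssim e^{-1.8cK}\qquad\text{for }0<c\leq1 .
\end{equation}
We can now deal with half of the unknowns.

\begin{lemma}\label{L.new1}
The quantities in~\eqref{E.new1} and~\eqref{E.new2} are well defined and satisfy the conditions of Definition~\ref{D.conf}.
\end{lemma}

\begin{proof}
By Lemma~\ref{L.shield} and~\eqref{E.m},
\[
E^\sharp=-\sum_nW_n[\sigma_n]-\rho^{-1}\sum_n\big(w_n-\rho W_n[m_n]\big).
\]
Using~\eqref{E.signal} with $c=1$, \eqref{E.row} and Lemma~\ref{L.sum}, we get $\norm{E^\sharp}_\cB\lesssim e^{-1.8K}+\rho^{1/2}$. Thus $\norm{E^\sharp}_\cB\leq e^{-K}$ if $K$ is large and $\rho$ is small.

Since $\int_{Q_{nj}}|\cC\nu^\pm_{nj}|\lesssim\ell_n$, it follows from~\eqref{E.local} that
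\begin{equation}\label{E.L1}
\int_{Q_{nj}}|\widetilde g-1|=O_\rho(\eps)\,|Q_{nj}|,
\end{equation}
so $\vartheta^\sharp=O_\rho(\eps)$.

The Cauchy kernel is odd, so $\int(\cC\nu^-_{nj})\,\nu^-_{nj}=0$. On the core centered at $z_{nj}^-$ we have $\gamma^+_{nj}\cC\nu^+_{nj}=-\zeta_{nj}^{-1}+O_\rho(\eps)$. By~\eqref{E.local},
\[
\int\widetilde g\,\nu^-_{nj}=1-\zeta_{nj}^{-1}+O_\rho(\eps),
\]
and therefore $\zeta^\sharp_{nj}=1+O_\rho(\eps)$.

The function $f$ in~\eqref{E.q} is the sum of $g-g_{nj}$ and the field of the other vortex of the pair. Hence $|f'|\lesssim\Gamma_{nj}^{-1}$ on the core, and $\norm{q^\pm_{nj}}\lesssim(r_n/\Gamma_{nj})^2=O_\rho(\eps^2)$. For small $\eps$, Lemma~\ref{L.core} applies and gives $\Omega[q^\pm_{nj}]\in\mathcal P$.
\end{proof}

\section{Estimates on the stress}\label{S.stress}

\subsection{The stress between two rows}

The next lemma shows that the low frequencies of $G_n$ are governed by the single amplitude~$a_n$. The point is that the error $e^{-1.1K}$ is much smaller than~$\lambda_n$.

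\begin{lemma}\label{L.G}
We have $\norm{G_n}\lesssim\rho^2$ and
\[
\norm{\Pi_n(\rho^{-2}G_n-\lambda_na_n)}\lesssim e^{-1.1K}+\rho^{1/2}.
\]
\end{lemma}

\begin{proof}
In~\eqref{E.wtilde} we decompose the field of each row as
\[
w_{n'}=\rho W_{n'}[\sigma_{n'}]+\rho W_{n'}\big[b_{n'}[E]\big]+\big(w_{n'}-\rho W_{n'}[m_{n'}]\big),
\]
and we apply Lemma~\ref{L.sum} at the points of~$L_n$, taking~\eqref{E.dist} into account. The third terms contribute $O(\rho^{3/2})$, and the second terms contribute $O(\rho e^{-K})$. By~\eqref{E.signal} with $c=\frac49$, the first terms with $n'\neq n,n+1$ contribute $O(\rho e^{-0.8K})$. For $n'=n,n+1$, the values of the first terms at $z^*$ are $O(\rho e^{-1.8K})$. Therefore, on~$L_n$,
\[
\rho^{-1}\widetilde w=V+O(e^{-0.8K}+\rho^{1/2}),\qquad V:=\big(W_n[\sigma_n]+W_{n+1}[\sigma_{n+1}]\big)\big|_{L_n}.
\]
By~\eqref{E.signal} with $c=\frac16$ we have $V=O(e^{-0.3K})$, so
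\begin{equation}\label{E.GV}
\rho^{-2}G_n=V^2+O(e^{-1.1K}+\rho^{1/2}).
\end{equation}
This proves the first claim.

The line $L_n$ lies at distance $d_n/2$ above the $n$th row and below the next one. By~\eqref{E.W}, only the positive frequencies of $\sigma_n$ and the negative frequencies of $\sigma_{n+1}$ contribute to~$V$. They are multiplied by $-2\pi\ell_n|k|e^{-|k|d_n/2}$ and by $-2\pi\ell_{n+1}|k|e^{-|k|d_n/2}$, respectively. Away from $k=0$ these symbols are smooth functions of $\ell_nk$ with bounded derivatives, while $\norm{a_n'}+\norm{a_{n+1}'}\lesssim\rho^3/\ell_n$. Freezing the symbols at the central frequencies thus produces an error~$O(\rho^3)$:
\[
V=-\pi k_ne^{-k_nd_n/2}\big(\ell_na_ne^{ik_nx}+\ell_{n+1}e^{-ik_nx}\big)+C_1e^{ik_{n-1}x}+C_2\,\overline{a_{n+1}}\,e^{-ik_{n+1}x}+O(\rho^3),
\]
where $C_1,C_2$ are bounded constants. When we square this expression, \eqref{E.freq} shows that $\Pi_n$ annihilates every product of the four main terms, except for the product of the first with the second. Hence $\Pi_nV^2=\lambda_n\Pi_na_n+O(\rho^3)$, and the lemma follows from~\eqref{E.GV}.
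\end{proof}

\subsection{The tension of a row}

The tension is very large, but for a straight row its main part is purely imaginary, whatever the modulation is. This is why the modulations do not spoil the vertical balance.

\begin{lemma}\label{L.tension}
We have $|\Sigma_{nj}|\lesssim\rho^{-6}\ell_n$ and $\norm{R_n}\lesssim\rho^{-1/2}\ell_n$.
\end{lemma}

\begin{proof}
We omit the index $n$ as before. Let $x=x_j+s_n/2$ be the vertical line that contains~$e_j$. On this line,
\[
\int_{e_j}|w_n^0|\,dy\lesssim\sum_{a\in\ZZ}s_n\ell_n\min\Big\{\frac1{|x-x_a|},\frac{\ell_n}{|x-x_a|^2}\Big\}\lesssim\ell_n\log\frac1\rho ,
\]
and the integral of $|w_n^0|^2$ over the complement of $e_j$ is $O(\ell_n)$ by~\eqref{E.row}. The last term in~\eqref{E.Sigma} is $O(s_n)$ by Lemma~\ref{L.G}. Using~\eqref{E.side}, we conclude that
\[
\Sigma_j=i\int_\RR w_n^0(x+iy)^2\,dy+O(\ell_n).
\]
By residues, the integral of $(z-z_a)^{-2}(z-z_b)^{-2}\,dy$ along this line is $4\pi(z_b-z_a)^{-3}$ if $a\leq j<b$, and it is zero if both poles lie on the same side. The resulting double series is absolutely integrable, so
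\[
\Sigma_j=8\pi\sum_{a\leq j<b}\frac{M_aM_b}{(b-a)^3s_n^3}\,\frac{i}{(1+i\kappa_{ab})^3}+O(\ell_n),\qquad\kappa_{ab}:=\frac{\eta_b-\eta_a}{(b-a)s_n}.
\]
Here $|\kappa_{ab}|\leq\rho^{9/2}$, the product $M_aM_b=s_n^2\ell_n^2(1+O(\rho))$ is real, and $\sum_{a\leq j<b}(b-a)^{-3}=\sum_dd^{-2}$. Since $\ell_n^2/s_n\lesssim\rho^{-6}\ell_n$, the first estimate follows. As $\re[i(1+i\kappa)^{-3}]=3\kappa+O(\kappa^2)$ for real $\kappa$, we also get
\[
\re\Sigma_j=\frac{24\pi\ell_n^2}{s_n^2}\sum_{a\leq j<b}\frac{\eta_b-\eta_a}{(b-a)^4}+O\big(\rho^{-6}\ell_n\cdot\rho\cdot\rho^{9/2}\big)+O(\ell_n).
\]
The increment $\eta_{j'+1}-\eta_{j'}$ appears in $\eta_b-\eta_a$ for exactly $(d-|j-j'|)_+$ of the pairs with $a\leq j<b$ and $b-a=d$. The last sum is therefore $(\cA\eta)_{j+1}-(\cA\eta)_j$, and the second estimate follows from~\eqref{E.R}.
\end{proof}

\begin{lemma}\label{L.new2}
The quantities in~\eqref{E.new3} and~\eqref{E.new4} satisfy the conditions of Definition~\ref{D.conf}.
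\end{lemma}

\begin{proof}
The sums in~\eqref{E.target} only involve indices with $|n'|\geq|n|$. By~\eqref{E.data}, \eqref{E.mult} and Lemma~\ref{L.tension},
\[
\norm{\Pi_nH_n}\lesssim\rho^3+\frac{\rho^3}{\ell_n}\sum_{|n'|\geq|n|}\rho^{-1/2}\ell_{n'}\lesssim\rho^{5/2}.
\]
Since $\lambda_n\geq e^{-K}$, Lemma~\ref{L.G} gives $\norm{a_n^\sharp}\lesssim e^{-0.1K}+e^K\rho^{1/2}$. Hence $\norm{a_n^\sharp}\leq1$ if $K$ is large and $\rho$ is small. The degree of $a_n^\sharp$ is at most $2\rho^3/\ell_n$ by the definition of~$\Pi_n$.

By~\eqref{E.mult} and Lemmas~\ref{L.G} and~\ref{L.tension}, we have $\norm{\xi_n}\lesssim\rho^{-4}\ell_n^2$ and $\norm{\xi_n'}\lesssim\rho^{-1}\ell_n$. As $\cA^{-1}$ is bounded and commutes with shifts, $\eta_n^\sharp$ is $N_n$-periodic and
\[
|\eta^\sharp_{nj}|\lesssim\rho^2\ell_n,\qquad|\eta^\sharp_{n,j+1}-\eta^\sharp_{nj}|\lesssim\rho^5s_n,\qquad|\tau^\sharp_{nj}|\lesssim\rho^{-6}\ell_n .
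\]
Each of these bounds improves the one in~\eqref{E.conf2} by a positive power of~$\rho$, which absorbs the implicit constant.
\end{proof}

\section{Fixed point and conclusion}\label{S.conclusion}

In this section we complete the proof of Proposition~\ref{P.front}. By Lemmas~\ref{L.new1} and~\ref{L.new2}, the formulas \eqref{E.new1}--\eqref{E.new4} define a map $\mathcal X\to\mathcal X$. Let us check that it is continuous.

The Cauchy transform sends convergent sequences in $\mathcal P$ to uniformly convergent sequences. Each $w_n$ therefore depends continuously on the configuration, locally uniformly in the plane. By~\eqref{E.row}, the series $\sum_nw_n$ converges on compact subsets of $\{|y|\neq1\}$, uniformly with respect to the configuration. Hence $E^\sharp$ is continuous, and so are $g$ and $\widetilde w$ in the supremum norm on each box. The series that define $\Pi_nH_n$ and the sum over boxes that defines $\vartheta^\sharp$ also converge uniformly, by Lemma~\ref{L.tension} and~\eqref{E.L1}. Together with Lemma~\ref{L.core}, this shows that every component of the map is continuous.

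By the Schauder--Tychonoff theorem there is a fixed point. We claim that it yields the desired front. The first equation in~\eqref{E.new1} says that
\begin{equation}\label{E.shielded}
\sum_nw_n=0\quad\text{on }\{|y|>1\},
\end{equation}
so $g=\widetilde g=1+\eps^2\widetilde w$. Let $u=\nabla^\perp\psi$ be the velocity in $S$ given by $u_2+iu_1=g$.

\subsection*{Step 1: there is no force on the cores}
Equation~\eqref{E.new4} implies that
\begin{equation}\label{E.low}
\widehat G_n(k)=\widehat H_n(k)\qquad\text{for }|k|\leq\rho^3/\ell_n .
\end{equation}
We claim that the Fourier coefficients of $G_n-G_{n-1}-R_n'$ vanish for $|k|\leq\frac23\rho^3/\ell_n$. In this range,~\eqref{E.low} applies to both $n$ and $n-1$. If $n\neq0$, the claim follows from $H_n-H_{n-1}=R_n'$. If $n=0$, the range reduces to $k=0$, and the claim follows because $c_+$ and $c_-$ have the same mean. By the definition of~$\mathcal I_n$, we conclude that
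\[
G_n-G_{n-1}=(\xi_n'+R_n)'.
\]
By~\eqref{E.R} and~\eqref{E.new3}, the average of $\xi_n'+R_n$ over $[x_{nj},x_{n,j+1}]$ has real part $\re\Sigma_{nj}$ and imaginary part $\im\Sigma_{nj}+4\pi\tau_{nj}$. Integrating by parts in~\eqref{E.box}, we obtain
\[
\oint_{\partial Q_{nj}}\widetilde w^2\,dz=-4\pi i\,(\tau_{nj}-\tau_{n,j-1}).
\]
On the other hand, $\oint_{\partial Q_{nj}}g\,dz=2\pi i\eps^4(\tau_{nj}-\tau_{n,j-1})$ by~\eqref{E.gamma}. Since $g^2=2g-1+\eps^4\widetilde w^2$, it follows that $\oint_{\partial Q_{nj}}g^2\,dz=0$. The vorticity is bounded on the box, so~\eqref{E.Blasius} applies and gives
\[
\gamma^+_{nj}\int g\,\nu^+_{nj}+\gamma^-_{nj}\int g\,\nu^-_{nj}=0 .
\]
The second integral vanishes by the first equation in~\eqref{E.new2}. Therefore
\begin{equation}\label{E.noforce}
\int\nu^\pm_{nj}\,\nabla\psi=0\qquad\text{for all }n,j .
\end{equation}

\subsection*{Step 2: the Euler equations hold in $S$}
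Fix a core, with center $z_c$, radius $r$, strength~$\gamma$ and shape $\Omega=\Omega[q]=F(\phi)/J$. By~\eqref{E.q} and Lemma~\ref{L.core},
\[
\gamma^{-1}\psi(z_c+rz)=\phi(z)/J+l(z)\qquad\text{in }\DD
\]
for some affine function~$l$. Let $F_1(s):=-\int_s^\infty F$. The function $F_1(\phi)$ vanishes for $|z|\geq\frac12$, so $\int F(\phi)\nabla\phi=0$. Then~\eqref{E.noforce} shows that $l$ is constant. As $q$ is harmonic, $\Delta\phi=2\pi F(\phi)$ in~$\DD$. By interior elliptic estimates, $\Omega$ is smooth and its derivatives are bounded independently of the core.

We define
\[
\beta(z_c+rz):=\frac12+\frac{2\pi\gamma^2}{r^2J^2}\,F_1(\phi(z))
\]
on each core, and $\beta:=\frac12$ on the rest of~$S$. This function is smooth and satisfies~\eqref{E.Bern}. Thus $u$ is a smooth steady Euler flow in $S$, with pressure $P:=\beta-\frac12|u|^2$.

The parameters $\rho$ and $\eps$ are now fixed, so $|\gamma^\pm_{nj}|$ and $r_n$ are both comparable to~$\ell_n$. Hence $\beta$ is bounded, and $|g_{nj}|+\ell_n|\nabla g_{nj}|\leq C$. By~\eqref{E.local}, $u$ and $P$ are bounded and $|\nabla u|\leq C/\ell_n$ on~$Q_{nj}$. This proves (ii) and~(iii).

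\subsection*{Step 3: gluing}
For $k\in\ZZ$, Cauchy's theorem gives
\[
\int_{L_n}\sum_{n'}w_{n'}\,e^{-ikz}\,dx=\int_{\{y=2\}}\sum_{n'\leq n}w_{n'}\,e^{-ikz}\,dx+\int_{\{y=-2\}}\sum_{n'>n}w_{n'}\,e^{-ikz}\,dx .
\]
By~\eqref{E.shielded}, the right-hand side tends to zero as $n\to\pm\infty$. Moreover, $\widehat G_n(k)\to\widehat c_\pm(k)$ by~\eqref{E.low} and Lemma~\ref{L.tension}. All these functions are uniformly bounded, so
\[
g|_{L_n}\rightharpoonup g_0|_{y=\pm1},\qquad(g-1)^2|_{L_n}\rightharpoonup\eps^4c_\pm\qquad\text{as }n\to\pm\infty,
\]
weakly-$*$ in $L^\infty(\TT)$. In view of~\eqref{E.flux} and~\eqref{E.c}, this means that
\[
\big(u_2,\;u_1u_2,\;u_2^2+P\big)\big|_{L_n}\rightharpoonup\big(U^\vartheta_\pm,\;0,\;(U^\vartheta_\pm)^2+P_\pm\big).
\]
We extend $(u,P)$ by $(U^\vartheta_\pm e_2,P_\pm)$ for $\pm y>1$. Integrating by parts between $L_{-n}$ and $L_n$ and letting $n\to\infty$, we see that the boundary terms cancel those coming from the exterior. The extension is therefore a weak solution on the cylinder.

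Finally, we normalize its stream function so that $\psi=\Psi_-(x)$ for $y<-1$. Then $\psi=\Psi_+(x-\vartheta)+C$ for $y>1$, with some constant~$C$. By~\eqref{E.norm} and the second equation in~\eqref{E.new1},
\[
2\pi C-2\pi\bar U\vartheta=\int_0^{2\pi}\big[\psi(x,1)-\psi(x,-1)\big]\,dx=-\int_Su_1=-2\pi\bar U\vartheta .
\]
Hence $C=0$, which is~(i). This completes the proof of Proposition~\ref{P.front}.

\section{Proof of the main theorems}\label{S.main}

\subsection{Annihilation of two Alfv\'en waves}\label{SS.waves}

We first construct a solution on the cylinder for $t\leq0$. Let $\mu\in C^\infty(\TT)$ be a nonzero function with zero mean and small $C^2$ norm. It will be the ratio of $v$ to $B$ on each magnetic field line in the front. Let $A_\pm$ be the inverse of the diffeomorphism $a\mapsto a\mp\int_0^a\mu$ of~$\RR$, and set
\[
\Theta(a):=\int_0^a\sqrt{1-\mu^2},\qquad\Psi_\pm:=\Theta\circ A_\pm,\qquad P_\pm:=0 .
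\]
The functions $A_\pm(x)-x$ are $2\pi$-periodic. In terms of the variable $a=A_\pm(x)$, we have
\begin{equation}\label{E.change}
dx=(1\mp\mu)\,da,\qquad U_\pm^2=\frac{1\pm\mu}{1\mp\mu}.
\end{equation}
Thus $\int_\TT U_\pm\,dx=\Theta(2\pi)$ and $\int_\TT U_\pm^2\,dx=2\pi$, so Proposition~\ref{P.front} applies. Let $u,P,\psi,\vartheta$ be given by this proposition. From now on we write $A_+$ for $A_+(\cdot-\vartheta)$.

Take $L\geq4$ and a smooth function $\chi:\RR\to[0,1]$ with $\chi=1$ on $(-\infty,2]$, $\chi=0$ on $[L,\infty)$ and $|\chi'|\leq4/L$. For $t\leq0$ we define $B:=\nabla^\perp A$, $v$ and $p$ by
\begin{equation}\label{E.sol}
\begin{aligned}
A&:=\Theta^{-1}(\psi),&v&:=\mu(A)B,&p&:=-P&&\text{for }|y|<1,\\
A&:=x+\chi(t+|y|)\,\big(A_\pm(x)-x\big),\quad&v&:=\pm(B-e_2),\quad&p&:=0&&\text{for }\pm y>1 .
\end{aligned}
\end{equation}
The function $A-x$ is Lipschitz and periodic in~$x$. For $1<\pm y<2-t$ we have
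\begin{equation}\label{E.wave}
B=\frac{e_2}{1\mp\mu(A)},\qquad v=\frac{\mu(A)\,e_2}{1\mp\mu(A)}.
\end{equation}
Hence the formulas in the first line of~\eqref{E.sol} hold in the whole region $|y|<2$.

Let us check the equations. For $|y|<2$, the fields $v$ and $B$ are steady, parallel and divergence-free, so~\eqref{MHDb} holds. As $u=\sqrt{1-\mu(A)^2}\,B$, we have
\[
v\otimes v-B\otimes B+p\,\mathrm{Id}=-(u\otimes u+P\,\mathrm{Id}),
\]
which gives~\eqref{MHDa}. For $|y|>1$ we use the Els\"asser variables $Z^\pm:=v\pm B$, in which~\eqref{MHD} reads $\partial_tZ^\pm+Z^\mp\cdot\nabla Z^\pm+\nabla p=0$ and $\Div Z^\pm=0$. For $\pm y>1$, the field $Z^\mp=\mp e_2$ is constant and $Z^\pm$ is a smooth divergence-free function of $(x,y\pm t)$, so these equations hold. Therefore $(v,B,p)$ is a bounded weak solution. It is smooth for $|y|\neq1$, and it equals $(0,e_2,0)$ for $|y|\geq L-t$.

Next we compute~$D$, which is supported on $|y|=1$. For $|y|<2$, the energy flux in~\eqref{E.D} is
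\[
\Big(\frac{|v|^2-|B|^2}2+p\Big)v=-\beta v,
\]
so $D=\Div(\beta v)$, and $v$ is of the form $\Phi(\psi)u$. On the outer side of $y=\pm1$, it follows from~\eqref{E.change} and~\eqref{E.wave} that
\[
\beta-\frac12=\frac{U_\pm^2-1}2=\frac{\pm\mu}{1\mp\mu}=\pm v_2 .
\]
Substituting into~\eqref{E.jump}, we obtain the local energy inequality:
\begin{equation}\label{E.Dformula}
D=\sum_\pm\left(\frac{\mu(A_\pm(x))}{1\mp\mu(A_\pm(x))}\right)^2\delta_{\{y=\pm1\}}\geq0 .
\end{equation}

As time goes on, the solution does not change in~$S$, it is translated rigidly in the regions $2-t<\pm y<L-t$, and the two regions where~\eqref{E.wave} holds shorten at unit speed. In the latter, $|B|^2-1=|v|^2\pm2v_2$ and $\int_\TT v_2\,dx=0$. Using~\eqref{E.change}, we conclude that
\begin{equation}\label{E.rateE}
\frac d{dt}\int|v|^2=\frac d{dt}\int\big(|B|^2-1\big)=-2\int_\TT\frac{\mu^2}{1-\mu^2}\,da<0 .
\end{equation}
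In the same way, for any bounded Borel function $\omega$ on~$\TT$,
\begin{equation}\label{E.rateH}
\frac d{dt}\int\omega(A)\,v\cdot B=-2\int_\TT\frac{\omega\mu}{1-\mu^2}\,da .
\end{equation}

Finally, let $d:=\big||y|-1\big|$. By Proposition~\ref{P.front}, $|\nabla v|+|\nabla B|\leq C(1+d^{-1})$. To estimate an increment of size $|h|\leq\frac14$, we use the boundedness of the fields where $d\leq2|h|$ and this gradient bound elsewhere. For $1<q<\infty$ and $t$ in a bounded interval, we get
\begin{equation}\label{E.Besov}
\int\big|(v,B)(\cdot+h,t)-(v,B)(\cdot,t)\big|^q\leq C|h|+C\int_{2|h|}^1\frac{|h|^q}{s^q}\,ds\leq C|h| ,
\end{equation}
where $C$ depends on $q$ and on the interval.

\subsection{Proof of Theorem~\ref{T.2D}}

Because of the symmetry $(v,B,p)\mapsto(\lambda v,\lambda B,\lambda^2p)(\cdot,\lambda t)$, we may assume that $T=1$. We take
\[
\mu(a):=\epsilon\,(\cos a+\cos2a)
\]
with $\epsilon>0$ small. For $\omega=1$, the right-hand side of~\eqref{E.rateH} is $-3\pi\epsilon^3+O(\epsilon^5)\neq0$. If $\epsilon$ is small enough and $L$ is then taken large, \eqref{E.sol} shows that $|v|\leq\delta|B|$.

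Let $N\geq L$ be an integer. For $0\leq t\leq1$, the rescaled solution
\begin{equation}\label{E.rescale}
(v,B,p)\big(Nx,Ny,N(t-1)\big)
\end{equation}
equals $(0,e_2,0)$ for $|y|\geq2$. Its restriction to $|y|\leq\pi$ thus defines a solution on $\TT^2\times[0,1]$. It is continuous in time with values in~$L^q$, since it is steady near its singular set. The remaining assertions follow from \eqref{E.Dformula}--\eqref{E.Besov}.\qed

\subsection{Proof of Theorem~\ref{T.3D}}

Again we may assume that $T=1$, and we start from the solution above. We will reverse the magnetic field on half of its field lines, to cancel its mean, and then add a third component.

By~\eqref{E.sol}, the Lipschitz function $A$ satisfies $\partial_tA+v\cdot\nabla A=0$ and $B\cdot\nabla A=0$ almost everywhere. By the chain rule and bounded pointwise approximation, every piecewise continuous function $\omega$ on $\TT$ satisfies
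\begin{equation}\label{E.renorm}
\partial_t\omega(A)+\Div\big(\omega(A)v\big)=0,\qquad\Div\big(\omega(A)B\big)=0 .
\end{equation}
In the steady region $|y|<2$, the coarea formula shows that $\{A>a\}$ has finite perimeter for almost every~$a$. For $|y|>1$ we have $\partial_xA\geq\frac12$, so the level sets of $A$ are graphs over $y$ with bounded slope. We can therefore fix $a_0\in(-1,1)$ such that all the sets $\{A>a\}$ with $a\in a_0+\frac\pi2\ZZ$ have locally finite perimeter, uniformly in time. Let
\[
\widetilde A:=\arcsin\sin(A-a_0),\qquad\widetilde B:=\nabla^\perp\widetilde A=\omega_0(A)B,\qquad\omega_0(a):=\sgn\cos(a-a_0).
\]
The function $\widetilde A$ is transported by~$v$, and $\widetilde B\otimes\widetilde B=B\otimes B$ almost everywhere. Hence $(v,\widetilde B,p)$ is a weak solution with the same energy density and the same distribution~$D$ as $(v,B,p)$. By~\eqref{E.rateH}, the derivative of its cross helicity is $-8\epsilon\cos a_0+O(\epsilon^3)\neq0$.

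We now pass to $\TT^2$ as in~\eqref{E.rescale}, dividing $\widetilde A$ by~$N$ and keeping the same notation. The flux function $\widetilde A$ is single-valued on~$\TT^2$, so $\widetilde B$ has zero mean. Let $\theta\in(0,1)$ be the fraction of the torus on which $\widetilde A>0$. It does not depend on time, by~\eqref{E.renorm}. For $\lambda\neq0$ we set
\[
B_3:=\lambda\big(\one_{\{\widetilde A>0\}}-\theta\big).
\]
By~\eqref{E.renorm}, the velocity $(v,0)$, the magnetic field $(\widetilde B,B_3)$ and the pressure $p$ solve~\eqref{MHD} on $\TT^3\times[0,1]$. Moreover, $\partial_tB_3^2+\Div(B_3^2v)=0$, so the new component changes neither $D$ nor the rate of decay of the magnetic energy. It does not contribute to the cross helicity either. This proves (i)--(iii).

The magnetic field has zero mean, and its modulus is at least $|\lambda|\min\{\theta,1-\theta\}$. A vector potential for it is $(\nabla^\perp\Delta^{-1}B_3,-\widetilde A)$, so
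\[
\mathcal H=-2\int_{\TT^3}\widetilde A\,B_3=-2\lambda\int_{\TT^3}\Big[(1-\theta)\max\{\widetilde A,0\}+\theta\max\{-\widetilde A,0\}\Big].
\]
The last integral is positive and, by~\eqref{E.renorm}, independent of time. We choose $\lambda$ so that $\mathcal H=\mathcal H_0$.

By the choice of $a_0$, the functions $\omega_0(A)$ and $B_3$ are bounded in $BV\cap L^\infty$, uniformly in time. This space is contained in the algebra $B^{1/q}_{q,\infty}\cap L^\infty$, so~\eqref{E.Besov} implies the bound in~\eqref{E.reg}. Continuity in time with values in $L^q$ follows from the continuity of translations. Finally, a Galilean transformation makes the mean velocity vanish. It changes the kinetic energy by a constant and preserves all the other properties.\qed

\begin{remark}\label{R.sym}
Before the Galilean transformation, the region $2<|y|\leq\pi$ is a union of slabs in which $(v,B)=(0,B_0)$, with $B_0$ a constant of the form $(0,\pm1,B_3)$. These slabs have length $2\pi-4>1$ in the direction of~$y$. Let $Y$ be a smooth divergence-free field supported in a small ball, chosen so that its translates by $tB_0$ stay in one slab for $0\leq t\leq1$. Adding $(Y,-Y)(\cdot-tB_0)$ to $(v,B)$ gives another solution, because $Z^+$ remains constant there. The new solution depends on the three coordinates, has the same distribution~$D$, and has nonzero helicity if $Y$ is small.
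\end{remark}

\subsection{Proof of Corollary~\ref{C.steady}}

We apply Proposition~\ref{P.front} with $\Psi_\pm(x)=x$ and $P_\pm=-\eps_0$. By~\eqref{E.jump},
\[
\Div(\beta u)=-\eps_0\,\delta_{\{y=1\}}+\eps_0\,\delta_{\{y=-1\}}.
\]
Let $\chi_0(y)$ be a smooth function that equals $0$ for $y\leq-\frac12$ and $1$ for $y\geq0$. We replace $\psi$ by $x+\chi_0(\psi-x)$ and $P$ by $-\eps_0+\chi_0(P+\eps_0)$. The new velocity and pressure equal $(e_2,-\eps_0)$ for $y\leq-\frac12$ and for $y>1$, so they descend to~$\TT^2$. They are smooth for $y\neq1$, and they solve the steady Euler equations with a smooth force $f$ supported in $-\frac12\leq y\leq0$. They have not been modified near $y=1$, so $f\cdot u-\Div(\beta u)=\eps_0\delta_{\{y=1\}}$. The Besov regularity follows as in~\eqref{E.Besov}.\qed

\appendix

\section{Dipole sheets}\label{A.sheets}

We use the notation of Section~\ref{SS.prelim}.

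\begin{lemma}\label{L.sheet}
For all $c>0$ we have $[W_n[m]]_{n,c}\lesssim\norm m$. If $\widehat m(k)=0$ for $|k|<\Lambda/\ell_n$, then
\[
[W_n[m]]_{n,c}\lesssim e^{-0.9c\Lambda}\norm m .
\]
\end{lemma}

\begin{proof}
The first bound is immediate from the integral in~\eqref{E.W}. For the second one, suppose that $d:=y-y_n\geq c\ell_n$, the other case being symmetric. Above the row, $W_n[m]$ and its derivative are power series in $e^{iz}$ that vanish to order at least $\Lambda/\ell_n$. By the Schwarz lemma, their maxima at height $d$ above the row are at most $e^{-0.9d\Lambda/\ell_n}$ times their maxima at height~$d/10$. The latter are controlled by the first bound.
\end{proof}

\begin{lemma}\label{L.sum}
Let $\frac16\leq c\leq1$ and $\mathcal J\subset\ZZ$. For $n\in\mathcal J$, let $V_n$ be a periodic function, holomorphic on $\{|y-y_n|\geq c\ell_n\}$, with $[V_n]_{n,c}\leq1$. Then $\norm{\sum_{n\in\mathcal J}V_n}_\cB\lesssim1$. Moreover, if $z\in S$ satisfies $|y-y_n|\geq c\ell_n$ for all $n\in\mathcal J$, then
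\[
\sum_{n\in\mathcal J}|V_n(z)-V_n(z^*)|+(1-|y|)\sum_{n\in\mathcal J}|V_n'(z)|\lesssim1 .
\]
\end{lemma}

\begin{proof}
Let $\ell:=\big||y|-1\big|$. For $|y|>1$ we have $|y-y_n|\geq\ell+\ell_n$. At a point $z\in S$ as in the statement, $|y-y_n|\geq\max\{c\ell_n,\ell-\ell_n\}\gtrsim\ell+\ell_n$. In both cases,
\[
\sum_n|V_n'(z)|\lesssim\sum_n\frac{\ell_n}{(\ell+\ell_n)^2}\lesssim\frac1\ell .
\]
It is also clear that $\sum_nV_n\to0$ as $|y|\to\infty$. It remains to estimate the differences. If $\ell_n\leq\ell$, both $V_n(z)$ and $V_n(z^*)$ are $O(\ell_n/\ell)$. If $\ell_n>\ell$, then $|y_n|<|y|$, so the distance to the row increases along the segment from $z$ to~$z^*$. This segment has length $2\ell$, and hence $|V_n(z)-V_n(z^*)|\lesssim\ell/\ell_n$. Summing the two geometric series proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L.shield}]
By linearity and the symmetry $z\mapsto-z$, we may assume that $E=0$ for $y<-1$ and $E=\sum_{k\geq1}E_ke^{ikz}$ for $y>1$. Take a smooth function $\varrho_0$ that equals $1$ for $t\leq1$ and $0$ for $t\geq\frac32$, and set $\varrho(t):=\varrho_0(t)-\varrho_0(3t/2)$. Then $\varrho\in C^\infty_c((0,\infty))$ and $\sum_{n\geq0}\varrho(\ell_nk)=1$ for $k\geq1$.

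For $n\geq0$, we define real trigonometric polynomials $f_n,h_n$ of zero mean by giving their coefficients for $k\geq1$:
\[
\widehat f_n(k):=\frac{\varrho(t)\,E_k\,e^{-ky_n}}{2\pi t\,(e^{2t/3}-1)},\qquad\widehat h_n(k):=-\frac32\,e^{t/3}\,\widehat f_n(k),\qquad t:=\ell_nk .
\]
Since $\ell_{n+1}=\frac23\ell_n$ and $kd_n=t/3$, formula~\eqref{E.W} gives
\[
W_n[f_n]+W_{n+1}[h_n]=\begin{cases}\sum_{k\geq1}\varrho(\ell_nk)E_ke^{ikz}&\text{for }y>1,\\[2pt] 0&\text{for }y<-1.\end{cases}
\]
The function $\ell_nE'(x+i+i\ell_n)$ is bounded by $\norm E_\cB$, and its Fourier coefficients are $ite^{-2t}E_ke^{-ky_n}$. The positive-frequency parts of $f_n$ and $h_n$ are obtained from it by multipliers that are fixed smooth, compactly supported functions of~$\ell_nk$. Hence $\norm{f_n}+\norm{h_n}\lesssim\norm E_\cB$.

We set $b_n[E]:=f_n+h_{n-1}$, with $f_n=h_n=0$ for $n<0$. By Lemma~\ref{L.sheet}, the series $\sum_nW_n[b_n[E]]$ converges locally uniformly on $\{|y|>1\}$, and its sum has the same Fourier coefficients as~$E$.
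\end{proof}

\section{Vortex cores}\label{A.cores}

\begin{proof}[Proof of Lemma~\ref{L.core}]
Take $F\in C_c^\infty((-1,1))$ with $F\geq0$ and $F(0)>0$. Let $\phi_0$ be the smooth radial solution of $\Delta\phi_0=2\pi F(\phi_0)$ on the plane with $\phi_0(0)=0$. Since $r\phi_0'(r)=2\pi\int_0^rF(\phi_0)s\,ds$, the derivative $\phi_0'$ is positive for $r>0$ and $\phi_0$ tends to infinity. Moreover, $\phi_0'$ is comparable to $r$ near the origin and to $1/r$ near infinity. Multiplying $F$ by a constant dilates~$\phi_0$, so we may assume that $\phi_0>2$ for $r\geq\frac12$.

For $f\in C^0(\overline\DD)$, let $\mathcal Nf$ be the function $\log|\cdot|*(f\one_\DD)$ minus its first-order Taylor polynomial at the origin. This defines a compact operator on $C^0(\overline\DD)$. We want to solve
\begin{equation}\label{E.core}
\phi-\mathcal NF(\phi)-q\int_\DD F(\phi)=0 ,
\end{equation}
which implies property~(ii). The left-hand side is a $C^1$ function of $(\phi,q)$. It vanishes at $(\phi_0,0)$, because $\phi_0-\mathcal NF(\phi_0)$ is radial, harmonic and zero at the origin. Its derivative with respect to $\phi$ at this point is $f\mapsto f-\mathcal N(F'(\phi_0)f)$. By the Fredholm alternative, this operator is invertible if it is injective.

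Let $f$ be in its kernel, and extend it to the plane as $\mathcal N(F'(\phi_0)f)$. Then $f$ is smooth, $\Delta f=2\pi F'(\phi_0)f$, and $f$ and $\nabla f$ vanish at the origin. Its angular Fourier modes solve
\[
f_k''+\frac1rf_k'-\frac{k^2}{r^2}f_k=2\pi F'(\phi_0)f_k .
\]
A nonzero solution that is bounded near the origin behaves there like a nonzero multiple of~$r^{|k|}$. Hence $f_k=0$ for $|k|\leq1$. If $|k|\geq2$, then $f_k=O(r^2)$ at the origin and $f_k=O(r^{-2})$ at infinity, because affine functions do not contribute to these modes. The function $\phi_0'$ solves the equation with $k=1$. The quotient $\varpi:=f_k/\phi_0'$ therefore satisfies
\[
\big(r(\phi_0')^2\varpi'\big)'=\frac{k^2-1}{r}\,(\phi_0')^2\,\varpi,
\]
and it tends to zero as $r\to0$ and as $r\to\infty$. By the maximum principle, applied to its real and imaginary parts, $\varpi=0$. Thus $f=0$.

The implicit function theorem now gives a solution of~\eqref{E.core} that depends continuously on small~$q$. If $c_0$ is small enough, then $\norm{\phi-\phi_0}\leq1$ and $J\geq\frac12\int F(\phi_0)$, and property~(i) follows.
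\end{proof}

\begin{thebibliography}{99}

\bibitem{BBV} R.~Beekie, T.~Buckmaster, V.~Vicol, Weak solutions of ideal MHD which do not conserve magnetic helicity, \emph{Ann. PDE} 6 (2020), Paper No.~1.

\bibitem{Bog} O.~I.~Bogoyavlenskij, Infinite symmetries of the ideal MHD equilibrium equations, \emph{Phys. Lett. A} 291 (2001), 256--264.

\bibitem{BLN} A.~Bronzi, M.~Lopes Filho, H.~Nussenzveig Lopes, Wild solutions for 2D incompressible ideal flow with passive tracer, \emph{Commun. Math. Sci.} 13 (2015), 1333--1343.

\bibitem{BDSV} T.~Buckmaster, C.~De Lellis, L.~Sz\'ekelyhidi Jr., V.~Vicol, Onsager's conjecture for admissible weak solutions, \emph{Comm. Pure Appl. Math.} 72 (2019), 229--274.

\bibitem{BV} T.~Buckmaster, V.~Vicol, Convex integration constructions in hydrodynamics, \emph{Bull. Amer. Math. Soc.} 58 (2021), 1--44.

\bibitem{CKS} R.~Caflisch, I.~Klapper, G.~Steele, Remarks on singularities, dimension and energy dissipation for ideal hydrodynamics and MHD, \emph{Comm. Math. Phys.} 184 (1997), 443--455.

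\bibitem{CCFS} A.~Cheskidov, P.~Constantin, S.~Friedlander, R.~Shvydkoy, Energy conservation and Onsager's conjecture for the Euler equations, \emph{Nonlinearity} 21 (2008), 1233--1252.

\bibitem{CP} A.~Cheskidov, Q.~Peng, Anomalous dissipation at Onsager-critical regularity, arXiv:2512.24568.

\bibitem{CR} R.~Coifman, R.~Rochberg, Representation theorems for holomorphic and harmonic functions in $L^p$, \emph{Ast\'erisque} 77 (1980), 11--66.

\bibitem{CET} P.~Constantin, W.~E, E.~Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.} 165 (1994), 207--209.

\bibitem{DIN} L.~De Rosa, M.~Inversi, M.~Nesi, Dissipation for codimension 1 singular structures in the incompressible Euler equations, arXiv:2412.08493.

\bibitem{DR} J.~Duchon, R.~Robert, Inertial energy dissipation for weak solutions of incompressible Euler and Navier--Stokes equations, \emph{Nonlinearity} 13 (2000), 249--255.

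\bibitem{EPP} A.~Enciso, J.~Pe\~nafiel-Tom\'as, D.~Peralta-Salas, H\"older continuous dissipative solutions of ideal MHD with nonzero helicity, arXiv:2507.23749.

\bibitem{Eyink} G.~Eyink, Energy dissipation without viscosity in ideal hydrodynamics I. Fourier analysis and local energy transfer, \emph{Physica D} 78 (1994), 222--240.

\bibitem{FLS} D.~Faraco, S.~Lindberg, L.~Sz\'ekelyhidi Jr., Bounded solutions of ideal MHD with compact support in space-time, \emph{Arch. Ration. Mech. Anal.} 239 (2021), 51--93.

\bibitem{FLS24} D.~Faraco, S.~Lindberg, L.~Sz\'ekelyhidi Jr., Magnetic helicity, weak solutions and relaxation of ideal MHD, \emph{Comm. Pure Appl. Math.} 77 (2024), 2387--2412.

\bibitem{GK} U.~Gebhardt, M.~Kiessling, The structure of ideal magnetohydrodynamics with incompressible steady flow, \emph{Phys. Fluids B} 4 (1992), 1689--1701.

\bibitem{GS1} M.~Giardi, L.~Sz\'ekelyhidi Jr., $C^{1/5^-}$ convex integration solutions of ideal MHD, arXiv:2604.12091.

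\bibitem{GS2} M.~Giardi, L.~Sz\'ekelyhidi Jr., Onsager's conjecture for ideal magnetohydrodynamics, arXiv:2609.19506.

\bibitem{GKN} V.~Giri, H.~Kwon, M.~Novack, The $L^3$-based strong Onsager theorem, arXiv:2305.18509.

\bibitem{GR} V.~Giri, R.-O.~Radu, The Onsager conjecture in 2D: a Newton--Nash iteration, \emph{Invent. Math.} 238 (2024), 691--768.

\bibitem{Isett} P.~Isett, A proof of Onsager's conjecture, \emph{Ann. of Math.} 188 (2018), 871--963.

\bibitem{IsettEnd} P.~Isett, On the endpoint regularity in Onsager's conjecture, arXiv:1706.01549.

\bibitem{KL} E.~Kang, J.~Lee, Remarks on the magnetic helicity and energy conservation for ideal magneto-hydrodynamics, \emph{Nonlinearity} 20 (2007), 2681--2689.

\bibitem{MNY} C.~Miao, Y.~Nie, W.~Ye, On Onsager-type conjecture for the Els\"asser energies of the ideal MHD equations, preprint, 2025.

\bibitem{NV} M.~Novack, V.~Vicol, An intermittent Onsager theorem, \emph{Invent. Math.} 233 (2023), 223--323.

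\bibitem{Shv} R.~Shvydkoy, On the energy of inviscid singular flows, \emph{J. Math. Anal. Appl.} 349 (2009), 583--595.

\bibitem{SV} D.~Smets, J.~Van Schaftingen, Desingularization of vortices for the Euler equation, \emph{Arch. Ration. Mech. Anal.} 198 (2010), 869--925.

\bibitem{Wolff} J.~Wolff, Sur les s\'eries $\sum A_k/(z-\alpha_k)$, \emph{C. R. Acad. Sci. Paris} 173 (1921).

\end{thebibliography}

\end{document}
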